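# Robust chaos is Hofer-generic on every closed symplectic manifold of dimension at least six

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed symplectic manifold of dimension at least six, any given lower bound on topological entropy holds on a Hofer-open and dense set of Hamiltonian diffeomorphisms. We prove analogous $C^0$ statements for autonomous Hamiltonians and for Reeb flows, including Reeb flows on standard contact spheres of dimension at least seven. The method is to blow up the ambient manifold away from an energy level. This leaves the dynamics unchanged but creates exponentially many Floer bars whose lengths grow linearly in time.

## 1. Results

All maps are $C^\infty$, and ambient manifolds are connected. Hofer's metric on $\mathrm{Ham}(M,\omega)$ is $d(\varphi,\psi)=\|\varphi\psi^{-1}\|$. Here $\|\varphi\|$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over Hamiltonians generating $\varphi$.

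**Theorem A.** *Let $(M,\omega)$ be a closed symplectic manifold of dimension at least $6$, and let $C>0$. Then $\{\varphi : h_{\rm top}(\varphi)>C\}$ contains a subset of $\mathrm{Ham}(M,\omega)$ that is open and dense in Hofer's metric.*

**Theorem B.** *Let $C>0$.*

1. *On every closed symplectic manifold of dimension at least $8$, the Hamiltonian flow has entropy greater than $C$ for a $C^0$-open and dense set of smooth functions.*
2. *On every closed, strongly fillable contact manifold of dimension at least $7$, the Reeb flow has entropy greater than $C$ for a $C^0$-open and dense set of contact forms defining the contact structure.*

### Previous work

Chor and Meiwes [CM] proved the conclusion of Theorem A for surfaces of genus at least two. They also announced, without details, similar statements for some higher-dimensional manifolds. Alves and Meiwes [AM2] proved that entropy is Hofer lower semicontinuous on every closed surface. This was extended by Hutchings [H] and by Alves, Meiwes and Sohn [AMS]. For Reeb flows in dimension three, Alves, Dahinden, Meiwes and Pirnapasov [ADMP] proved $C^0$ lower semicontinuity at generic contact forms. These proofs use the entropy forced by braids or links of periodic orbits, which is a low-dimensional phenomenon.

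In all dimensions, Çineli, Ginzburg and Gürel [CGG] bound entropy below by the growth rate of the number of Floer bars exceeding a fixed length. This does not by itself give robustness, since $d(\varphi^k,\psi^k)$ can be as large as $k\,d(\varphi,\psi)$. Robust entropy in higher dimensions is known when it has a global cause, such as a suitable symplectic mapping class [KK] or a contact structure with exponential homological growth [MS, AM1].

Theorem A has no hypothesis on the topology of $M$. To my knowledge, even one Hofer-open set of positive entropy was not previously known on $\mathbb{CP}^n$ for $n\ge3$. The same applies to $C^0$-open sets of contact forms on standard spheres of dimension at least seven.

The method does not settle Theorem A in dimension four. It uses the Lagrangian Floer theory of Fukaya, Oh, Ohta and Ono for general closed symplectic manifolds, through the three facts stated in §2.

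### Outline

The suspension of a Hamiltonian diffeomorphism of $M$ is the flow on a hypersurface in $M\times S^2$. A Hofer-small perturbation moves this hypersurface only $C^0$-slightly. We may therefore change the ambient manifold at a small distance from the hypersurface without affecting any of the perturbed systems.

We use this freedom to blow up a submanifold containing a nonpositively curved Lagrangian $K$. The resulting manifold contains two Lagrangians whose relevant chords are geodesics of $K$. These chords all have the same sign, and Stokes' theorem shows that cancelling them costs energy proportional to time. They therefore survive a small perturbation repeated at every step.

The construction is motivated by the principle that a blow-up contains the Floer theory of its centre [Sm, AAK], although we use no theorem of that kind.

**Notation.** We use $\iota_{X_H}\omega=-dH$. For $x\in\mathbb C^n$ put $\rho=\pi|x|^2$ and $B(R)=\{\rho<R\}$. The disc of area $A$ is $D(A)$. Its action-angle coordinates are $(\tau,t)$, with $t\in S^1=\mathbb R/\mathbb Z$ and area form $d\tau\wedge dt$.

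## 2. A criterion for robust entropy

Let $X$ be a closed symplectic manifold. Let $\Lambda_0$ be the Novikov ring of series $\sum c_iT^{\lambda_i}$ with $c_i\in\mathbb Q$ and $0\le\lambda_i\to\infty$. Gradings are taken modulo two. We use the following facts about closed oriented spin Lagrangians in $X$.

**(F1)** For a given bulk class, the obstructions to a weak bounding cochain lie in the rational cohomology of the Lagrangian in positive even degrees. Obstructions in the image of $H^*(X;\mathbb Q)$ can be removed by changing the bulk class [FOOO1, Theorem C and §3.8].

**(F2)** Suppose that $P\pitchfork Q$ carry weak bounding cochains for the same bulk class. Given a compatible almost complex structure $J$, there is an operator $\partial$ on the free $\Lambda_0$-module $CF$ generated by $P\cap Q$. It connects only points of opposite intersection sign. Its square is a scalar, the difference of the two potentials. The matrix entry between $x$ and $y$ is divisible by $T^\lambda$ if every stable $J$-holomorphic strip joining them has area at least $\lambda$ [FOOO1, §§3.7–3.8, in particular Proposition 3.7.17].

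**(F3)** If $\partial^2=0$, then $CF$ is a direct sum of $m_0$ copies of $\Lambda_0$ and of complexes $\Lambda_0\xrightarrow{T^{\lambda_i}}\Lambda_0$. For every Hamiltonian diffeomorphism $\theta$ with $\theta(Q)\pitchfork P$,
$$\#(\theta(Q)\cap P)\ \ge\ m_0+2\,\#\{i:\lambda_i>\|\theta\|\}.$$
This is [FOOO1, Theorem J], with the corrected proof in [FOOO2, Theorem 6.1].

Call a pair $(P,Q)$ of closed oriented spin Lagrangians *good* if:

- $H^{2i}(X;\mathbb Q)\to H^{2i}(P;\mathbb Q)$ is onto for every $i$;
- $Q$ is a rational homology sphere of odd dimension;
- the intersection number $P\cdot Q$ is nonzero.

**Lemma 1.** *Let $(P,Q)$ be good, let $\Phi\in\mathrm{Ham}(X)$, and put $Q_k=\Phi^k(Q)$. Let $J$ be a compatible almost complex structure and $\alpha$ a $1$-form on $X$ with*
$$\alpha|_P=0,\qquad |d\alpha(v,Jv)|\le\omega(v,Jv)\quad\text{for all }v\in TX.$$
*Suppose that there is $\gamma>0$ such that, for every $k\ge1$:*

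1. *$Q_k\pitchfork P$, and $\alpha|_{Q_k}=da_k$ for a function $a_k$;*
2. *there is a set $S_k\subset P\cap Q_k$ such that $|a_k(x)-a_k(y)|\ge\gamma k$ whenever $x\in S_k$ and $y\in P\cap Q_k$ have opposite signs.*

*Then every $\Psi\in\mathrm{Ham}(X)$ with $d(\Psi,\Phi)<\gamma$ satisfies*
$$h_{\rm top}(\Psi)\ge\limsup_{k\to\infty}\tfrac1k\log\#S_k.$$

*Proof.* By (F1), $P$ has a weak bounding cochain for some bulk class. So does $Q_k$ for the same class, because it has no cohomology in positive even degrees. If the scalar $\partial^2$ were nonzero, then over the fraction field $\partial$ would be an isomorphism between the spans of the positive and negative intersection points. This contradicts $P\cdot Q_k\ne0$. Hence $\partial^2=0$.

For a stable $J$-holomorphic strip $u$ joining $x$ and $y$, Stokes' theorem gives
$$\int u^*\omega\ \ge\ \Big|\int u^*d\alpha\Big|=|a_k(x)-a_k(y)|.$$
(This comparison of areas is in the spirit of Fukaya's trick [Fu].) By (F2), every matrix entry into or out of $S_k$ is divisible by $T^{\gamma k}$.

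The homology of $CF/T^{\gamma k}CF$ therefore has a direct summand $(\Lambda_0/T^{\gamma k})^{\#S_k}$. By the decomposition in (F3), this homology consists of $m_0+2\#\{i:\lambda_i\ge\gamma k\}$ copies of $\Lambda_0/T^{\gamma k}$, together with summands killed by a smaller power of $T$. So that number of copies is at least $\#S_k$, and (F3) gives
$$\#(\theta(Q_k)\cap P)\ge\#S_k\qquad\text{if }\|\theta\|<\gamma k\text{ and }\theta(Q_k)\pitchfork P. \tag{1}$$

We finish with the Crofton argument of [CGG]. Choose finitely many functions $u_i$ whose differentials span $T^*X$ everywhere. Let $\theta_s$ be the time-one map of $\sum s_iu_i$. On a neighbourhood of a small closed ball $\mathcal B$ of parameters, $\|\theta_s\|\le1$ and $s\mapsto\theta_s(x)$ is a submersion for every $x$.

Hence the incidence manifold $\{(s,x):\theta_s(x)\in P\}$ submerses to $X$. Let $L\subset X$ be any closed half-dimensional submanifold. The part of the incidence manifold in $\mathcal B\times L$ has dimension $\dim\mathcal B$. By compactness, its volume is at most $c\,\mathrm{vol}(L)$, with $c$ independent of $L$. Sard's theorem and the area formula show that $\theta_s(L)\pitchfork P$ for almost every $s$, and that
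$$\int_{\mathcal B}\#(\theta_s(L)\cap P)\,ds\le c\,\mathrm{vol}(L).$$

Take $L=\Psi^k(Q)$. For large $k$,
$$\|\theta_s\Psi^k\Phi^{-k}\|\le1+k\,d(\Psi,\Phi)<\gamma k.$$
By (1), $c\,\mathrm{vol}(\Psi^k(Q))\ge \mathrm{vol}(\mathcal B)\,\#S_k$. Yomdin's theorem [Y] says that the exponential growth rate of these volumes is at most $h_{\rm top}(\Psi)$. ∎

## 3. A symplectic hypersurface containing a geodesic flow

Fix $n\ge3$. Let $N$ be a point if $n$ is even and $\mathbb{CP}^1$ if $n$ is odd. Then $d=n+\dim_{\mathbb C}N$ is even. Put $E=\mathbb{CP}^n\times N$, with Fubini–Study forms giving lines area one. Identify the affine part of $\mathbb{CP}^n$ symplectically with $B(1)$.

**Lemma 2.** *There exist*

- *a closed symplectic submanifold $Z\subset E$ of real codimension two,*
- *an open set $Z^\circ\subset Z$ with a symplectic product neighbourhood $Z^\circ\times D(\sigma_0)$, relatively compact in $B(1)\times N$,*
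- *closed Lagrangians $K,V,V'$ of $Z^\circ$, and a compact Lagrangian ball $\Delta\subset B(1)\times N$,*

*with the following properties.*

**(a)** *$V$ and $V'$ are transverse spheres, and $V\cdot V'=\pm1$.*

**(b)** *$\Delta\cap Z=\partial\Delta=V'$. In $Z^\circ\times D(\sigma_0)$, the ball $\Delta$ is the product of $V'$ with the nonnegative real radius.*

**(c)** *$K$ is orientable, has a metric of nonpositive curvature, and has fundamental group of exponential growth. In a Weinstein neighbourhood $U\subset Z^\circ$ of $K$, the spheres $V,V'$ are the cotangent fibres over distinct points $q,q'$.*

**(d)** *If $n$ is odd, then $K=K_0\times S^1$ with a product metric. The chart $U\times D(\sigma_0)\to B(1)\times N$ is the product of a chart $U_0\times D(\sigma_0)\to B(1)$, where $U_0\subset T^*K_0$, with a Weinstein chart of a circle in $N$.*

*Proof.* **A real hypersurface.** Let $K_0=\Sigma_2\times T^{n-3}$, where $\Sigma_2$ is the closed oriented surface of genus two. It embeds as a hypersurface of $\mathbb R^n$: start with $\Sigma_2\subset\mathbb R^3$ and repeatedly form hypersurfaces of revolution.

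Choose a smooth function on $\mathbb R^n$, negative outside a ball, whose nonnegative set consists of two lobes touching at one point $o$. We require that $o$ be the only critical point on the zero level, with local form $x_1^2-x_2^2-\dots-x_n^2$. We also require that each small positive level consist of a copy of $K_0$ in one lobe and a sphere $S$ in the other.

Approximate this function in $C^3$ on a larger ball by a quotient $f=f_0/f_1$ of real homogeneous polynomials of equal degree. Choose them generically, so that $\{f_1=0\}\subset\mathbb{CP}^n$ is smooth and $df_0,df_1$ are independent on the base locus. After subtracting a constant, $f$ has the properties just listed on that ball, by stability of Morse singularities.

For small $c>0$, the hypersurface $Z_0=\{f_0=cf_1\}$ is smooth. Its real locus has components $K_0$ and $S$, which are Lagrangian.

Let $\Theta$ be the Lefschetz thimble of $o$ over $[0,c]$, that is, the ascending manifold of $\mathrm{Re}\,f$ up to level $c$ [Se, §16]. It is a Lagrangian ball on which $f$ is real. Its boundary $V_0\subset Z_0$ is a Lagrangian sphere.

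Complex conjugation preserves $\Theta$, and the real points of $\Theta$ form the two real gradient rays leaving $o$. Thus $V_0$ meets each of $K_0$ and $S$ exactly once. Both intersections are transverse. Indeed, each is an isolated fixed point of conjugation on $V_0$, so conjugation acts there by $-1$ on $TV_0$, while it acts by $+1$ on the tangent space of the real locus.

**The case of even $n$.** Take $Z=Z_0$, $K=K_0$, $\Delta=\Theta$ and $V'=V_0$. Let $V$ be a small generic Hamiltonian perturbation of the Dehn twist of $V_0$ along $S$. It meets $K$ transversely in one point, different from $V'\cap K$.

The Picard–Lefschetz formula gives $[V]=[V_0]\pm[S]$. Since $V_0$ has odd dimension, $V_0\cdot V_0=0$. Hence $V\cdot V'=\pm1$.

**The case of odd $n$.** Let $w$ be the affine coordinate of $N$. Choose a function $\beta_0(|w|)\in[0,1]$ that vanishes for $\frac34\le|w|\le\frac43$ and equals $1$ outside $\frac12<|w|<2$. For small $\mu>0$ put
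$$u(w)=c\big(1-\mu\,\beta_0(|w|)(w^2+w^{-1})\big),\qquad Z=\{f_0=u(w)f_1\}\subset E,$$
where $u$ is regarded as a map to $\mathbb{CP}^1$.

Over $\frac12\le|w|\le2$, the set $Z$ is $C^1$-close to the product of $Z_0$ with this annulus, so it is a symplectic submanifold. Elsewhere it is the holomorphic pullback of the smooth total space of the pencil. It is smooth there because the critical values of $u$ are $\infty$ or close to $c$, and these are regular values of the pencil. Put $K=K_0\times\{|w|=1\}$.

The function $u$ has three simple real zeros,
$$w_1\approx\mu,\qquad w_2\approx\mu^{-1/2},\qquad w_3\approx-\mu^{-1/2}.$$
Let $\Gamma'=[w_1,w_2]$. Let $\Gamma$ be a smooth embedded arc that follows $\Gamma'$ from $w_1$ to $\frac34$, passes to the negative real axis inside $\{\frac34\le|w|<1\}$, and then follows that axis to $w_3$. On the interiors of both arcs, $u$ takes values in $(0,c]$.

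The set
$$\{(x,w)\in\Theta\times\Gamma' : f(x)\le u(w)\}$$
is a smooth ball, as one sees in Morse coordinates for $f|_\Theta$. It is Lagrangian and meets $Z$ exactly in its boundary. Call it $\Delta$, and call its boundary $V'$. Let $V$ be the boundary of the analogous ball over $\Gamma$.

These are matching spheres whose paths can be moved to meet only at $w_1$. They then meet transversely in the single critical point over $w_1$, so $V\cdot V'=\pm1$. Near $K$, the original spheres are the products of $V_0$ with the radial arcs through $w=-1$ and $w=1$. Perturb $V$ away from $K$ to make it transverse to $V'$.

**Normal forms.** Set $u=c$ when $n$ is even. Near $K\cup V\cup V'$, the hypersurface $Z$ is cut out transversely by $u-f$, which is real and nonnegative on $\Delta$. So the symplectic normal bundle has a trivialization there in which the inward normal of $\Delta$ is real and positive.

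Choose a smooth tubular neighbourhood that induces this trivialization and maps $V'\times\mathbb R$ into a slight extension of $\Delta$. The pulled-back form and the product form agree along $Z^\circ$, and both vanish on $V'\times\mathbb R$. The primitive of their difference given by the radial homotopy also vanishes on $V'\times\mathbb R$. Moser's vector field is therefore tangent to this Lagrangian. This gives (b) for small $\sigma_0$.

For odd $n$, first carry out this construction for $(Z_0,\Theta)$. Near $K$, use the product of the result with the annulus. The Moser argument does not change a chart that is already symplectic, so we obtain (d).

Finally, a Weinstein chart can be chosen to have prescribed transverse Lagrangians as its fibres over finitely many points. Applying this to $K_0$ gives (c). ∎

By the Cartan–Hadamard theorem, geodesics from $q'$ to $q$ correspond to lifts of $q$ to the universal cover. Since $\pi_1(K)$ grows exponentially, there is $h_K>0$ such that
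$$\#\{\text{geodesics from }q'\text{ to }q\text{ of length}\le\ell\}\ge e^{h_K\ell}\qquad\text{for all large }\ell. \tag{2}$$

## 4. Inserting robust entropy

Both theorems follow from the next statement.

**Proposition 3.** *Let $X_0$ be a closed symplectic manifold of dimension $2n+2\ge8$, and let $G_0\in C^\infty(X_0)$. Suppose that $X_0$ contains a symplectically embedded $B(R)\times D(A+m)$, with $0<m<A$, on which*
$$G_0=\tau-A\ \text{ where }\tau\ge A-m,\qquad G_0<-m\ \text{ where }\tau<A-m.$$
*Given $C>0$, there are $\delta\in(0,\frac14)$ and a smooth function $F:S^1\times\mathbb C^n\to\mathbb R$, constant outside $S^1\times B(1)$, such that the following holds for all sufficiently small $r>0$.*

*On $\{|G_0|<m\}$ define*
$$G_r=G_0+rF(t,x/\sqrt r),$$
*extending the second term by its constant value. Let $G'$ be a smooth function on $\{|G_r|\le r\}$ with $|G'-G_r|\le\delta r$. Then the flow of $G'$ on the compact invariant set $\{|G'|\le r/2\}$ has entropy greater than $C$.*

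*Proof.* Multiply the symplectic form and the Hamiltonians by $1/r$. This does not change any flow. We may thus take $r=1$ and assume that $R,A,m$ are as large as we like, with fixed ratios. We must choose $F$ and $\delta$ independently of this large scale.

Fix an integer $j>1+A/R$. Choose
$$R>r_1>\dots>r_{j-1}>2,\qquad r_j=1,\qquad r_1+\dots+r_j=A,$$
and put $A_l=r_1+\dots+r_l$.

### Step 1. The blow-ups

We modify $X_0\times N$ by symplectic blow-ups [McS, Chapter 7]. Put
$$x_l=e^{-2\pi i lt}x,\qquad \tau_l=\tau+l\rho-A_l,\qquad\tau_0=\tau.$$
The coordinate change $(x,\tau,t)\mapsto(x_l,\tau_l,t)$ is symplectic.

Blow up $\{x=0,\tau=0\}\times N$ with size $r_1$. This removes $\{\rho+\tau<r_1\}=\{\tau_1<0\}$ and collapses the boundary along the orbits of $\tau_1$. In the result, $\{\rho<r_1\}$ is a chart in $B(r_1)\times N\times\mathbb C$. Its first coordinate is $x_1$, and $(\tau_1,t)$ are action-angle coordinates on $\mathbb C$.

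Repeat at the origin of the new chart, with sizes $r_2,\dots,r_j$. The $l$-th blow-up removes $\{\rho+\tau_{l-1}<r_l\}=\{\tau_l<0\}$. The last exceptional divisor is $E=\mathbb{CP}^n\times N$. Write
$$\tau'=\tau_j=\tau+j\rho-A,\qquad z=(x_j,w)\in B(1)\times N.$$
Then $E=\{\tau'=0\}$, and $(z,\tau',t)$ are coordinates over its affine part.

Now regard $Z\subset E$ as a submanifold of real codimension four. Over $Z^\circ$ it has a product neighbourhood with two disc factors. Their action-angle coordinates are $(\sigma,\vartheta)$, from $D(\sigma_0)$, and $(\tau',t)$. After shrinking $Z^\circ$ slightly, extend this to a standard symplectic neighbourhood of $Z$.

Blow up $Z$ with size $\varepsilon<\min(\sigma_0/2,1/8)$. Over $Z^\circ$ this removes $\{\sigma+\tau'<\varepsilon\}$. Take $\varepsilon$ so small that the closure of the removed neighbourhood lies in $\{\tau'<1/8\}$ and meets $\{z\in\Delta\}$ only in its product part. These choices are made in the size-one blow-up of $B(2)\times N\times D(2)$, so they do not depend on the large scale.

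We also modify the region above $\tau=A$. Since $m$ is large, the annulus $\{A+m/2<\tau<A+m\}$ contains an ellipse of area $2$ with one axis on $\{t=0\}$. Identify it with $D(2)$ by an affine area-preserving map sending the lower half of that axis to the positive real radius. In this copy of $B(2)\times N\times D(2)$, repeat the last two blow-ups, of sizes $1$ and $\varepsilon$.

Call the resulting closed symplectic manifold $X$.

### Step 2. A good pair

In the coordinates $(z,\tau',t)$, define
$$Q=\Delta\times\{\tau'=\varepsilon\},\qquad P=V\times\{\sigma=\varepsilon\}\times\{t=0\}.$$
All our rotations of $x$ are trivial at angle zero. So $P$ continues upward along $\{t=0\}$, enters the ellipse, and has the same description there. We let it end at the upper blow-ups.

Near the locus $(\sigma,\tau')=(\varepsilon,0)$, smooth normal coordinates on the blow-up are
$$\zeta_1=\sqrt{\tau'/\pi}\;e^{2\pi i(t-\vartheta)},\qquad \zeta_2=\sqrt{(\sigma+\tau'-\varepsilon)/\pi}\;e^{2\pi i\vartheta}.$$
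In these coordinates $P=V\times\{\zeta_1=\bar\zeta_2\}$. Thus the $\vartheta$-circle closes up smoothly at both ends, and $P$ is a Lagrangian diffeomorphic to $V\times S^2$.

Exchanging the two disc factors in this calculation shows that the $t$-circle of $Q$ closes up smoothly over $\partial\Delta$. So $Q$ is a Lagrangian homeomorphic to $\partial(\Delta\times D^2)=S^{d+1}$.

The dimensions $\dim V=d-1\ge3$ and $\dim Q=d+1$ are odd. Both $P$ and $Q$ are spin. The only even cohomology of $P$ is $H^0\oplus H^2$. The group $H^2(P;\mathbb Q)$ is generated by the restriction of the exceptional divisor $\{\zeta_2=0\}$, which meets $\{\mathrm{pt}\}\times S^2$ once transversely. Finally, by Lemma 2(b),
$$P\cap Q=(V\cap V')\times\{\sigma=\tau'=\varepsilon,\ \vartheta=t=0\}.$$
The intersection is transverse and $P\cdot Q=\pm1$. Hence $(P,Q)$ is good.

### Step 3. The Hamiltonian

Let $L=K\times\{\sigma=\varepsilon\}\subset B(1)\times N$, with the product metric. If $p$ is the cotangent coordinate in $U$, then $\xi=(p,\sigma-\varepsilon)$ is a cotangent coordinate near $L$. For odd $n$, Lemma 2(d) splits it as $\xi=(\xi_0,\xi_1)$, where $\xi_0$ depends only on $x_j$ and $\xi_1$ only on $w$. For even $n$, put $\xi_0=\xi$ and $\xi_1=0$.

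Put $b=\varepsilon/4$. Let $0<\eta<\varepsilon/12$ be small enough that $\{|\xi_0|\le3\eta,\ |\xi_1|\le3\eta\}$ lies in the chart. We also require that no number $k/\eta$, $k\ge1$, be the length of a geodesic from $q'$ to $q$. This excludes only countably many $\eta$. We fix $\eta$ in Step 5.

Choose a smooth nondecreasing $\beta:[0,\infty)\to[0,\frac18]$ with $\beta(s)=bs^2$ for $s\le2$ and $\beta(s)=\frac18$ for $s\ge3$. Define
$$W_0=\beta(|\xi_0|/\eta)\ \text{ on }\mathbb C^n,\qquad W_1=\beta(|\xi_1|/\eta)\ \text{ on }N,\qquad W=W_0+W_1,$$
extending by $\frac18$ outside the charts. The flow of $W_1$ rotates circles and fixes the remaining points, so it has zero entropy.

Choose a smooth function $\chi(\rho)\le\min(\rho,1)$ that is constant for $\rho\ge1$ and equals $\rho$ near $\Delta\cup(Z^\circ\times D(\sigma_0))$. Define
$$F(t,x)=j\chi(\rho)-W_0(e^{-2\pi ijt}x)-\varepsilon+b.$$
On $\{|G_0|<m\}\times N$ put $\widehat G=G_0+F-W_1$. In the embedded region,
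$$\widehat G=\tau+j\chi(\rho)-A-\varepsilon+b-W. \tag{3}$$

**Claim.** *The slab $\mathcal S=\{|\widehat G|\le b/2\}$ is disjoint from the closures of all the regions removed in Step 1.*

The upper regions lie where $G_0>m/2$, so they miss $\mathcal S$ for large $m$. For the lower regions, (3) gives on $\mathcal S$
$$\tau'\ \ge\ \tau+j\chi(\rho)-A\ \ge\ \tfrac58\varepsilon+W\ >0. \tag{4}$$
Since $A-A_l\ge j-l$ and $\chi\le\min(\rho,1)$, we get for $l\le j$
$$\tau_l>A-A_l-j\chi+l\rho\ge(j-l)(1-\chi)\ge0.$$
This deals with the first $j$ blow-ups.

For the blow-up along $Z$, inequality (4) shows that only points with $W<\frac18$ need checking. Such points lie over $U$ and have $\sigma>\varepsilon-3\eta>\frac34\varepsilon$. By (4), they satisfy $\sigma+\tau'>\varepsilon$. This proves the claim.

Fix a smooth function $v:[0,\infty)\to[0,1]$, vanishing outside $(0.9,1.1)$, with
$$v'>0\text{ on }(0.9,0.95),\qquad v=1\text{ on }[0.95,1.05],\qquad v'<0\text{ on }(1.05,1.1).$$
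Define $\kappa$ by $\kappa(1-s^2)=\int_s^\infty v$, extended by a constant on $[1,\infty)$. Then $\kappa'$ is supported in $(-\frac14,\frac14)$. Put $\kappa_1=\max|\kappa'|$.

The function $\mathcal G=\kappa(\widehat G/b)$ extends to $X_0\times N$, locally constant off $\mathcal S$. By the claim, it defines a smooth function on $X$. Let $\Phi$ be its time-one map.

### Step 4. The hypotheses of Lemma 1

On $Q$ we have $\widehat G=b-W$. Hence $Q\cap\mathcal S\subset\{|\xi|<2\eta\}$, and near this set
$$\widehat G=\tau'-\varepsilon+b\,(1-|\xi|^2/\eta^2).$$
The flow of $\mathcal G$ there preserves $\tau'$ and $|\xi|$. On $\{\tau'=\varepsilon\}$ it combines a rotation in $t$ with the flow of $\kappa(1-|\xi|^2/\eta^2)$ on $T^*L$.

Since $Q$ is invariant under rotation in $t$, we have $Q_k=\Delta_k\times\{\tau'=\varepsilon\}$. Near $L$, the ball $\Delta$ is the cotangent fibre over $(q',\vartheta=0)$. We obtain $\Delta_k$ by moving each covector $\xi$ of this fibre backwards along its geodesic through the distance
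$$\ell_k(|\xi|)=\frac k\eta\,v(|\xi|/\eta).$$
The rest of $\Delta$ is unchanged.

**Intersection points.** Near $L$, the Lagrangian $P$ is cut out by three conditions: $t=0$, $\sigma=\varepsilon$, and the base point in $K$ equals $q$. The geodesic flow preserves $\sigma$. So, apart from the original points of $P\cap Q$, the points of $P\cap Q_k$ correspond to the nonzero solutions $p\in T^*_{q'}K$ of
$$\exp_{q'}\!\big(-\ell_k(|p|)\,p/|p|\big)=q. \tag{5}$$
There are no solutions with $\ell_k=0$, since $q\ne q'$. There are none with $\ell_k=k/\eta$, by the choice of $\eta$.

Because $K$ is oriented and nonpositively curved, $\exp_{q'}$ is an orientation-preserving local diffeomorphism. The map $p\mapsto\ell_k(|p|)p/|p|$ has Jacobian
$$\ell_k'(|p|)\,\big(\ell_k(|p|)/|p|\big)^{\dim K-1}.$$
The conditions on $\sigma$ and $t$ contribute identity blocks to a triangular derivative. Therefore all the intersections are transverse, and the sign of a solution of (5) is a fixed sign times the sign of $\ell_k'(|p|)$. In particular,

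> all intersection points with $|\xi|\le\eta$ have the same sign.

Let $S_k$ consist of the intersection points with $|\xi|\le\eta$ and $\ell_k\le k/(2\eta)$. Each value in $(0,k/\eta)$ is taken exactly once by $\ell_k$ on $[0,\eta]$. So $S_k$ is in bijection with the geodesics from $q'$ to $q$ of length at most $k/(2\eta)$. By (2),
$$\limsup_{k\to\infty}\tfrac1k\log\#S_k\ge\frac{h_K}{2\eta}. \tag{6}$$

**The $1$-form.** Let $\lambda$ be the Liouville form of $T^*L$. Choose a cutoff $\nu_1$ supported in $(0.8,1)$ and equal to $1$ on $[0.9,0.95]$. Choose another cutoff $\nu_2$ supported in $(\varepsilon/2,2\varepsilon)$ with $\nu_2(\varepsilon)=1$. Put
$$\alpha_0=\nu_2(\tau')\,\nu_1(|\xi|/\eta)\,\frac{\lambda}{|\xi|}.$$
Its support lies in $\{\sigma+\tau'>\varepsilon\}$, so it is a smooth form on $X$. It vanishes on $P$, where the base point in $K$ is constant and $\sigma=\varepsilon$.

The form $\lambda/|\xi|$ is the pullback of the contact form on the unit cotangent bundle. It vanishes on fibres, is preserved by the unit-speed geodesic flow, and equals $1$ on the generator of that flow. Hence it restricts to $-d\ell_k$ on $\Delta_k$. It follows that $\alpha_0|_{Q_k}=-da_k^0$, where
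$$a_k^0=\begin{cases}\ell_k(|\xi|)&\text{where }|\xi|\le\eta,\\ k/\eta&\text{on the rest of }Q_k.\end{cases}$$
If $x\in S_k$, then $a_k^0(x)\le k/(2\eta)$. If $y$ has the opposite sign, then $y\notin\{|\xi|\le\eta\}$, so $a_k^0(y)=k/\eta$.

Fix a compatible $J$ near $\operatorname{supp}\alpha_0$, independently of the large scale, and extend it to $X$. Choose $c_0$ with $|d\alpha_0(\cdot,J\cdot)|\le c_0\,\omega(\cdot,J\cdot)$ as quadratic forms. Lemma 1 applies with $\alpha=-\alpha_0/c_0$ and $\gamma=1/(2\eta c_0)$. Together with (6), it gives
$$d(\Psi,\Phi)<\gamma\quad\Longrightarrow\quad h_{\rm top}(\Psi)\ge\frac{h_K}{2\eta}. \tag{7}$$
The constant $\gamma$ does not depend on the large scale.

### Step 5. Returning to $X_0$

Fix $\eta$ so small that $b\,h_K/(2\eta\kappa_1)>C$. Then fix $0<\delta<b/8$ with $2\kappa_1\delta/b<\gamma$.

Let $G'$ be as in the proposition, and put $\widehat G'=G'-W_1$. It is defined near $\mathcal S$, since $|G_0+F|\le b/2+1/8$ there. The function $\kappa(\widehat G'/b)$ agrees with $\mathcal G$ near $\{|\widehat G|=b/2\}$. Extend it from $\mathcal S$ to a smooth function $\mathcal G'$ on $X$ by setting it equal to $\mathcal G$ elsewhere.

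We have $|\mathcal G'-\mathcal G|\le\kappa_1\delta/b$. So the time-one map $\Psi$ of $\mathcal G'$ satisfies $d(\Psi,\Phi)<\gamma$, and (7) applies.

The map $\Psi$ is the identity outside $\mathcal S\cap\{|\widehat G'|\le b/4\}$. This set is untouched by the blow-ups and lies in $\{|G'|\le\frac12\}\times N$. On each level of $\widehat G'$ in it, $\Psi$ is a time-$s$ map of the product of the flows of $G'$ and $-W_1$, with $|s|\le\kappa_1/b$. The second flow has zero entropy.

Every ergodic measure on this set is supported on one level. The variational principle and (7) therefore give
$$\frac{h_K}{2\eta}\le h_{\rm top}(\Psi)\le\frac{\kappa_1}{b}\,h_{\rm top}\big(\varphi^1_{G'}|_{\{|G'|\le1/2\}}\big).$$
By the choice of $\eta$, the last entropy exceeds $C$. ∎

## 5. Proofs of the theorems

In each case it suffices to find, arbitrarily close to a given system, an open ball on which the entropy exceeds $C$. The union of these balls is then open and dense.

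### Proof of Theorem A

Let $\dim M=2n$, and let $H$ be a $1$-periodic Hamiltonian generating the given diffeomorphism. Normalize it so that $H_t(x_0)=0$ at some point $x_0$, for all $t$. Cutting off near $x_0$ gives a Hamiltonian $H^0$, arbitrarily $C^0$-close to $H$, that vanishes on a Darboux ball $B(R)$.

Put $A=\max|H^0|+3$ and $m=1$. Let $X_0=M\times S^2$, where $S^2$ has action-angle coordinates $(\tau,t)\in[0,2A]\times S^1$. Define
$$G_0=\tau-A+\varrho(\tau)H^0(t,x),$$
where $\varrho\in[0,1]$ equals $1$ on $[1,2A-1]$ and vanishes near the poles. Then $\varrho=1$ on $\{|G_0|<1\}$, and Proposition 3 applies.

For small $r$, the Hamiltonian $H_r=H^0+rF(t,x/\sqrt r)$ is $C^0$-close to $H$. Its time-one map is therefore Hofer-close to the given diffeomorphism.

Let $H'$ be any $1$-periodic Hamiltonian with $|H'-H_r|\le\delta r$, and take $G'=\tau-A+H'$. Each level in $\{|G'|\le r/2\}$ is a graph over $M\times S^1$, and its flow is the suspension of $\varphi_{H'}^1$ with return time one. Proposition 3 gives $h_{\rm top}(\varphi^1_{H'})>C$.

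It remains to see that every $\psi$ with $d(\psi,\varphi^1_{H_r})<\delta r/2$ arises in this way. Write $\psi=\varphi^1_{H_r}\varphi^1_I$, where $\int_0^1(\max I_t-\min I_t)\,dt<\delta r/2$. After reparametrizing time and subtracting a function of $t$, we may assume that $|I|\le\delta r$ and that $I$ vanishes near $t=0,1$. Then
$$H'_t=(H_r)_t+I_t\circ(\varphi^t_{H_r})^{-1}$$
is $1$-periodic, generates $\psi$, and satisfies $|H'-H_r|\le\delta r$. ∎

### Proof of Theorem B(1)

After a $C^0$-small change and subtraction of a constant, the given function vanishes on a Darboux ball. Choose a very small $B(R)\times D(2A)$ inside this ball. A further $C^0$-small change makes the function equal to $\tau-A$ there. Call the result $G_0$, and apply Proposition 3 with $m=A/2$.

Extend $G_r$ to the whole manifold by cutting off $G_r-G_0$ outside $\{|G_0|\le m/2\}$. For small $r$, the extension is $C^0$-close to $G_0$. Every smooth function within $\delta r$ of it has entropy greater than $C$. ∎

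### Proof of Theorem B(2)

Let $Y$ have dimension $2n+1$. Positive contact forms correspond to positive functions $H$ on the symplectization $SY$ that are homogeneous of degree one under the Liouville scaling. On every level, the flow of $H$ is conjugate to the Reeb flow. Fix such an $H$.

**Finding the disc.** The standard sphere minus a point is contactomorphic to standard $\mathbb R^{2n+1}$. Hence any proper compact subset of the sphere has a neighbourhood that embeds in a Darboux chart of $Y$. So $SY$ contains, compatibly with scaling, an open cone in $\mathbb C^n\times\mathbb C$ containing $\{\mathrm{Re}\,x_1\ge0\}\setminus\{0\}$.

The curve $\{y:H(0,y)=1\}$ is transverse to the radial field. Thus, for $x_0=(s,0,\dots,0)$ with $s>0$ small, the set $\{y:H(x_0,y)\le1\}$ is a smooth star-shaped disc. Let $A$ be its area. Let $\tau(y)$ be the homogeneous function equal to $A$ on its boundary. Identify a slightly larger disc symplectically with a round one, so that $\tau$ is the action coordinate near that boundary.

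The homogeneous functions $H$ and $\tau/A$ agree on the circle $\{x_0\}\times\{\tau=A\}$. Interpolating with a scale-invariant cutoff, we may make $H=\tau/A$ near this circle. This changes the contact form by an arbitrarily $C^0$-small amount, and $H<1$ still holds on the interior of the disc. So $G_0=A(H-1)$ satisfies the local hypothesis of Proposition 3, with a small ball centred at $x_0$ and a small $m$.

By [CE], $Y$ has a symplectic cap. Glue a rescaled filling and a rescaled cap to a long compact piece of $SY$. This gives a closed $X_0$ containing our chart and a neighbourhood of $\{H=1\}$. Extend $G_0$ so that $|G_0|>m$ on the filling and the cap. Apply Proposition 3 with the constant $AC$.

**Homogeneous perturbations.** Let $g_r$ be the scale-invariant function that equals $(G_r-G_0)/A$ on $\{H=1\}$. Then $g_r=O(r)$. On $\{|G_r|\le r\}$ we have $H=1+O(r)$. The gradient of $G_r-G_0$ is $O(\sqrt r)$, so on this set
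$$G_r=G_0+Ag_r+O(r^{3/2}).$$

Let $g$ be any smooth function on $Y$ with $|g-g_r|<\delta r/(2A)$. Put $G'=A\big((1+g)H-1\big)$. On $\{|G_r|\le r\}$,
$$|G'-G_r|\le A|g-g_r|+O(r^{3/2})\le\delta r$$
once $r$ is small, uniformly in $g$.

On each level, the flow of $G'$ is the Reeb flow corresponding to $(1+g)H$, run at speed $A$. By Proposition 3, this Reeb flow has entropy greater than $C$. These contact forms make up a $C^0$-open set arbitrarily close to the given form. ∎
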